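# Extreme eigenvalues of sparse band matrices: Gaussian fluctuations, a critical law, and localization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study sparse random band matrices with mean degree $D$ and band width $W$ on a torus of side $L$, in dimensions $d\le3$. For polynomial $D$ up to an explicit threshold, we show that the extreme eigenvalues are given by a nonlinear functional of the field of local average degrees. The spectral edge undergoes a transition at the length $\ell=(DW^8)^{1/(8-d)}$. For $L\ll\ell$, the largest eigenvalue is asymptotically Gaussian and its eigenvector equidistributes. For $L\asymp\ell$, it converges to a new law: the solvability threshold of $\alpha\Delta w+w^2+\xi=\kappa$, where $\xi$ is white noise. On larger tori, the eigenvector concentrates in a single region of diameter $\ell^{1+o(1)}$. The mean-field Gaussian law of He and Knowles is thus one of three regimes.

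## 1. Introduction and main results

Join sites of a $d$-dimensional torus of side $L$ independently, with range $W$ and mean degree $D$. Give each edge a random sign, and divide the resulting matrix by $\sqrt D$. Its spectrum approximately fills $[-2,2]$. Two limiting cases of this model have been studied in depth at the spectral edge.

The first is the mean-field case $W=L$, with $N=L^d$ vertices. The extreme eigenvalues have Tracy–Widom fluctuations for $D\ge N^{1/3+\varepsilon}$ [10, 17]. Huang, Landon and Yau [13] found that they become Gaussian below $N^{1/3}$. He and Knowles [12] proved this for all $N^\varepsilon\le D\le N^{1/3-\varepsilon}$: the extreme eigenvalues follow one random variable, essentially the average degree. The lower-order corrections, and the Tracy–Widom term beneath them, were obtained in [16, 14]. In this geometry, edge localization occurs at degrees of order $\log N$ and below [1].

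The second is the dense case $D\asymp W^d$. Sodin [20] found a transition at $W\asymp L^{5/6}$ for $d=1$, and Liu and Zou [18] at $W\asymp L^{1-d/6}$ for $d\le3$. See [21] for delocalization of the edge eigenvectors.

When the matrix is both sparse and spatially structured, the average degree becomes a random field. We determine how the edge responds to this field.

The closest result we know is that of Chakraborty and Luh [6]. For dense unsigned band graphs in $d=1$, they show that degree fluctuations drive a transition at the Perron edge, with a white-noise Schrödinger operator as critical limit. That edge is created by the mean of the matrix and lies far outside the semicircle. At the semicircle edge we find a nonlinear response, with different exponents and a different limit law.

We use a block variance profile, as in [8]. The large parameter is $W$. Let $L=nW$, $N=L^d$ and $M=W^d$. Divide $(\mathbb Z/L\mathbb Z)^d$ into cubic blocks of side $W$, indexed by $\mathbb T=(\mathbb Z/n\mathbb Z)^d$, and let $[x]$ be the block containing $x$. We identify functions on $\mathbb T$ with block-constant functions of $x$, and with diagonal matrices. The Laplacian on $\mathbb T$ is
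$$\Delta f(a)=\sum_{i=1}^d\big(f(a+e_i)+f(a-e_i)-2f(a)\big).$$

**Definition 1.1 (Sparse band matrix).** Fix $d\in\{1,2,3\}$, $\theta\in(0,1/(2d)]$, and a bounded symmetric random variable $X$ with $\mathbb EX^2=1$. Put $s=I+\theta\Delta$. Let $H$ be the real symmetric matrix with zero diagonal and
$$H_{xy}=D^{-1/2}A_{xy}X_{xy}.$$
Here $A_{xy}$ is Bernoulli with mean $p_{xy}=Ds_{[x][y]}/M$, and $X_{xy}$ is a copy of $X$. All these variables are independent up to symmetry.

Throughout, we fix $\varepsilon>0$ and assume
$$1\le n\le W^{1/\varepsilon},\qquad W^\varepsilon\le D\le W^{-\varepsilon}\min\{N^{1/3},W^{\gamma_d}\},\qquad(\gamma_1,\gamma_2,\gamma_3)=(\tfrac25,1,\tfrac34).\tag{1.1}$$
An event has *very high probability* if its complement has probability $O(W^{-C})$ for every $C$.

Define the degree field
$$Z(a)=\frac1M\sum_{x\in a}\big((H^2)_{xx}-\mathbb E(H^2)_{xx}\big).$$
For $f:\mathbb T\to\mathbb R$, define
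$$\Lambda(f)=\min_{v:\mathbb T\to\mathbb R}\ \max_{a\in\mathbb T}\ (\theta\Delta v+v^2+f)(a).\tag{1.2}$$
The relevant length and energy scales are
$$\ell=(DW^8)^{1/(8-d)},\qquad\ell_*=\min\{L,\ell\},\qquad\kappa_*=(D\ell_*^d)^{-1/2}.$$

**Theorem 1.2.** *There are $\delta>0$ and a deterministic $E_*=2+O(D^{-1/3})$ such that, with very high probability,*
$$\lambda_{\max}(H)=E_*+\Lambda(Z)+O(W^{-\delta}\kappa_*).$$

Replacing $H$ by $-H$ gives the same formula for $-\lambda_{\min}(H)$. For $n=1$ we have $\Lambda(Z)=Z$, which is the edge result of [12] for these matrices.

Let $u$ be a unit eigenvector for $\lambda_{\max}(H)$. Let $\mu$ be the probability measure on $\mathbb R^d/\mathbb Z^d$ that spreads the mass $\sum_{x\in a}u_x^2$ uniformly over the cell $a/n+[0,1/n)^d$. Set
$$\sigma=\Big(\frac{2\,\mathbb EX^4}{DN}\Big)^{1/2},\qquad\alpha_W=\frac{\theta}{n^2\sqrt\sigma}\asymp\Big(\frac\ell L\Big)^{2-d/4}.$$

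**Theorem 1.3 (Limit laws).**

*(i) If $\alpha_W\to\infty$, then $(\lambda_{\max}(H)-E_*)/\sigma$ converges in law to $\mathcal N(0,1)$, and $\mu$ converges in probability to Lebesgue measure.*

*(ii) Let $\alpha\in(0,\infty)$, and let $\xi$ be white noise on $\mathbb R^d/\mathbb Z^d$. Almost surely there is a unique triple consisting of a number $\mathcal L_\alpha$, a continuous function $w$ and a continuous positive probability density $\rho$ such that, as distributions,*
$$\alpha\Delta w+w^2+\xi=\mathcal L_\alpha,\qquad\alpha\Delta\rho+2w\rho=0.\tag{1.3}$$
*The number $\mathcal L_\alpha$ is the least $\kappa$ for which $\alpha\Delta w+w^2+\xi=\kappa$ has a continuous solution. If $\alpha_W\to\alpha$, then*
$$\Big(\frac{\lambda_{\max}(H)-E_*}{\sigma},\ \mu\Big)\overset{\mathrm d}\longrightarrow\big(\mathcal L_\alpha,\ \rho(x)\,\mathrm dx\big).$$

**Theorem 1.4 (Localization length).** *Fix $\gamma>0$.*

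*(i) With probability $1-o(1)$, some cube of side at most $W^\gamma\ell$ carries a fraction $1-o(1)$ of the mass $\sum_xu_x^2$.*

*(ii) With very high probability, every cube $I$ made of blocks satisfies $\sum_{x\in I}u_x^2\le W^\gamma(|I|/\ell_*^d)^{1/2}$, where $|I|$ is its number of sites.*

The transition therefore occurs at $W\asymp L^{1-d/8}D^{-1/8}$. For $d=1$, Sodin's $L^{5/6}$ is replaced by $L^{7/8}D^{-1/8}$.

**Remark 1.5.** Integrating (1.3) gives $\mathcal L_\alpha=\int\xi+\int w^2$. The two terms are independent, because $w$ depends only on $\xi-\int\xi$. The second term is nonnegative. It is also unbounded, as one sees by testing (1.3) against a smooth, positive, nonconstant density. By Cramér's theorem, $\mathcal L_\alpha$ is not Gaussian. Its left tail is Gaussian, so it is not Tracy–Widom either. The first equation in (1.3) is a real version of the random-field cubic equation of Parisi and Sourlas [19], whose critical dimension is eight.

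**Remark 1.6.** The bound $N^{1/3}$ in (1.1) is the mean-field crossover. For $d=1,2$, the value $D=W^{\gamma_d}$ is exactly where $\ell$ reaches the dense length $W^{6/(6-d)}$, so we expect these bounds to be sharp. For $d=3$ that happens at $D=W^2$, and our restriction is presumably technical. The symmetry of $X$ is essential to our proof. For $L\gg\ell$, we do not identify the extreme value law of $\Lambda(Z)$.

Section 2 collects tools and Section 3 describes the argument. Sections 4–6 prove the three theorems from two propositions, which are established in Sections 7 and 8.

## 2. Preliminaries

Constants may depend on $d,\theta,\varepsilon$ and the law of $X$. We write $Y\prec Y'$, or $Y=O_\prec(Y')$, if $|Y|\le W^cY'$ with very high probability for every $c>0$. These bounds are uniform in deterministic parameters, so they hold simultaneously for polynomially many parameter values. We use $\|\cdot\|$ for the supremum norm of a function and the operator norm of a matrix. Distances on $\mathbb T$ are periodic $\ell^\infty$ distances.

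Set
$$\eta=D^{-1/3},\qquad m=\sqrt{\kappa_*},\qquad r=\ell_*/W=\min\{n,m^{-1/2}\},\qquad K=(m-\theta\Delta)^{-1}.$$
Then $DMr^d=m^{-4}$. The matrix $K$ has nonnegative entries, largest on the diagonal, and row sums $1/m$.

**Lemma 2.1.** *We have*
$$\sum_bK_{ab}^2\lesssim m^{-2}r^{-d},\qquad1\lesssim K_{aa}\le W^{-\varepsilon/2}M\kappa_*,\tag{2.1}$$
$$\sum_a|K_{0,a+b}+K_{0,a-b}-2K_{0a}|\lesssim|b|^2\log W.\tag{2.2}$$
*For $k\ge1$ and $f:\mathbb Z^d\to\mathbb R$,*
$$|\nabla f(a)|\lesssim\max_{|b-a|\le2k}\big(k^{-1}|f(b)|+k|\Delta f(b)|\big).\tag{2.3}$$
*Finally, if $\rho>0$ on $\mathbb T$ and $|\Delta\rho|\le k^{-2}\rho$, then $|\nabla\rho|\lesssim\rho/k$.*

*Proof.* Fourier summation gives the first bound. It also bounds $K_{aa}$ by $(mn^d)^{-1}$ plus a constant times $m^{-1/2}$, $\log W$ or $1$, for $d=1,2,3$ respectively. By (1.1), $N\kappa_*^{3/2}\ge W^{3\varepsilon/4}$. Since $\kappa_*\ge(DM)^{-4/(8-d)}$, we also have $M\kappa_*^{5/4}\ge W^{5\varepsilon/7}$ for $d=1$, and $M\kappa_*\ge W^{2\varepsilon/3}$ for $d=2,3$. This proves (2.1).

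The second differences of the heat kernel at time $t$ have $\ell^1$ norm $O(|b|^2/(1+t))$, which gives (2.2). The bound (2.3) is the standard interior gradient estimate; see the difference estimates in [15, Chapters 4 and 6].

For the last claim, the maximum principle gives $e^{t\Delta}\rho\asymp\rho$ for $t\lesssim k^2$. By the parabolic Harnack inequality [7], the values of $\rho$ on a ball of radius $2k$ are therefore comparable. Now apply (2.3). ∎

For a positive probability vector $\rho$ on $\mathbb T$, put
$$\mathcal I(\rho)=\frac{\theta^2}4\sum_a\frac{(\Delta\rho(a))^2}{\rho(a)}.$$
The next lemma is proved in Appendix A.

**Lemma 2.2.** *For each $f$ there are a function $w$ and a positive probability vector $\rho$ with*
$$\theta\Delta w+w^2+f=\Lambda(f),\qquad\theta\Delta\rho+2w\rho=0.\tag{2.4}$$
*Every positive probability vector $\rho'$ satisfies*
$$\langle f,\rho'\rangle-\mathcal I(\rho')=\Lambda(f)-\sum_a\rho'\Big(w+\frac{\theta\Delta\rho'}{2\rho'}\Big)^2.\tag{2.5}$$
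*In particular, the left side has maximum $\Lambda(f)$, attained at $\rho$. If $\|Kf\|\le\beta m$ with $\beta\ge1$, then $|\Lambda(f)|\le2\beta^2\kappa_*$ and $\|w\|\lesssim\beta^4m$.*

**Lemma 2.3.** *Let $F=F(H)$ satisfy $|F|\le W^C$. Suppose that resampling $H_{xy}$ changes $F$ by $O_\prec(\beta([x])/(DM))$, where $\beta$ is deterministic and $W^{-C}\le\|\beta\|_{\ell^2}\le W^C$. Then*
$$F-\mathbb EF\prec(DM)^{-1/2}\|\beta\|_{\ell^2}.$$

*Proof.* Among the entries with a row in a given block, only $O_\prec(DM)$ differ from their independent copies. The sum of the squared changes is thus $O_\prec(\|\beta\|_{\ell^2}^2/(DM))$. Apply the $L^p$ Efron–Stein inequality [5], which bounds $\|F-\mathbb EF\|_p$ by $C_p$ times the $L^p$ norm of the square root of this sum. ∎

We record two bounds:
$$\|KZ\|\prec m,\qquad\|H\|\le2+O_\prec(\eta).\tag{2.6}$$
The first follows from Lemma 2.3 and (2.1). For the second, condition on the absolute values of the entries. By [3, Theorem 1.1 and Corollary 3.2], the conditional mean of $\|H\|$ is at most
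$$2(1+\eta)\max_x(H^2)_{xx}^{1/2}+C\sqrt{\log N/(\eta D)}.$$
Now use Bernstein's inequality for the rows, and convex concentration for the signs.

## 3. Outline of the proof

We work at real energies above the spectrum. For deterministic $z\in\mathbb R$ and $V:\mathbb T\to\mathbb R$, set
$$G=(z-V-H)^{-1},\qquad g_x=G_{xx},\qquad F_a=\frac1{M^2}\sum_{x,y\in a}G_{xy}^2.$$
Let $\omega(t)=\frac12(\sqrt{1+4t}-1)$. When $G$ is positive definite, define
$$R_{xy}=H_{xy}G_{xy}-\omega(H_{xy}^2g_xg_y),\qquad R_x=\sum_yR_{xy}.$$
The diagonal of the identity $(z-V-H)G=I$ reads
$$z-V=\Psi(g)+R/g,\qquad\Psi_x(g)=\frac1{g_x}\Big(1+\sum_y\omega(H_{xy}^2g_xg_y)\Big).\tag{3.1}$$

With $R=0$, these are Aomoto's equations [2] for the Green function on the universal cover of the graph. They contain all the corrections in powers of $1/D$ at once, and take the place of the self-consistent polynomials of [17, 13, 12]. Formula (1.2) can be viewed as a large-scale form of the min–max formula of Garza-Vargas and Kulkarni [11] for the spectral radius of the cover.

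The proof has three parts.

1. If $F_a\le q$ for all $a$, then block averages of $R$ are $O_\prec(q)$. This is fluctuation averaging in the spirit of [9], but it requires no smallness of individual off-diagonal entries.

2. A Lyapunov–Schmidt reduction eliminates the oscillations of $g$ inside blocks. What remains is $\theta\Delta v+v^2+Z+V\approx z-E_*$.

3. We lower $z$ in small steps. To keep $F_a$ small, we add a negative potential on the block $a$. This decreases $G$, so the a priori upper bounds persist. The resulting change of $\sum_{x\in a}g_x$ controls $F_a$, and the effective equation shows that this change is small.

The descent continues almost to $E_*+\Lambda(Z+V)$, which gives the upper bound. If the spectrum ended earlier, the effective equation would hold below its solvability threshold. This gives the lower bound. The results on eigenvectors follow by varying $V$.

## 4. Proof of Theorem 1.2

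Let $P$ denote averaging over blocks, and put $P^\perp=I-P$. Define the event
$$\Xi(q)=\{z-V-H>0,\ \ \max_xg_x\le2,\ \ \max_aF_a\le q\}.$$
In the next two propositions, $z,V,q$ are deterministic and $M^{-1}\le q\le W^{-c}$ for a fixed $c>0$. Their proofs are in Sections 8 and 7, respectively.

**Proposition 4.1.** *Let $\beta_x\in[-1,1]$ be functions of the squared entries of $H$. On $\Xi(q)$,*
$$\frac1M\sum_{x\in a}\beta_xR_x\prec q,\qquad\frac1M\sum_{x\in a}R_x^2\prec q,\qquad R_x\prec q^{1/4}+D^{-1/2}.$$

**Proposition 4.2.** *There are a constant $c_0>0$ and deterministic $\varphi=1+O(\eta)$ and $E_*=2+O(\eta)$ with the following property. Let $z=E_*+\kappa$ with $|\kappa|\le1$, and let $\|KV\|\le2m$. Put $\bar v=Pg-\varphi$. On $\Xi(q)\cap\{\|g-1\|\le c_0\}$, we have $\|P^\perp g\|\prec\eta+q^{1/4}$, and there is a function $v=\bar v+O_\prec(\eta m)$ on $\mathbb T$ such that*
$$\theta\Delta v+v^2+Z+V=\kappa+O(\|v\|^3)+O_\prec\big((\eta+q^{1/4})\|v\|^2+\eta(\kappa_*+|\kappa|)+q\big).\tag{4.1}$$

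We may decrease $c_0$ without changing the other constants. Theorem 1.2 is the case $V=0$ of the following statement.

**Theorem 4.3.** *Let $\delta=\varepsilon/2000$. Uniformly in deterministic $V$ with $\|KV\|\le m$, with very high probability,*
$$|\lambda_{\max}(H+V)-E_*-\Lambda(Z+V)|\le2W^{-\delta}\kappa_*.$$

*Proof.* Write $f=Z+V$, $\Lambda=\Lambda(f)$ and $Y=Kf$, and take $w$ from (2.4). By (2.6) and Lemma 2.2, we may assume
$$\|Y\|+\|w\|\le W^\delta m,\qquad|\Lambda|\le W^\delta\kappa_*.$$
Note that $\eta,m\le W^{-600\delta}$ and $\|V\|\lesssim m$.

Put $\kappa_1=W^{-100\delta}$, and restrict $\kappa$ to the grid $\kappa_1+N^{-10}\mathbb Z$. We use the two propositions for only polynomially many deterministic parameters, so we may assume that all their conclusions hold. For $|\kappa|\le\kappa_1$, set
$$\nu^2=W^{2\delta}\kappa_*+|\kappa|,\qquad q=W^{-10\delta}\nu^2.$$
By (2.1), $q\ge1/M$. Call $\kappa$ *good* if
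$$\Xi(q)\text{ holds},\qquad\|g-1\|\le c_0/2,\qquad\bar v\le w.$$

*Step 1: $\kappa_1$ is good.* For $E_*+\kappa_1\le z\le10$, the bound (2.6) gives $0<G\le2/\kappa_1$ and $g\ge1/13$. Hence $F_a\le4/(M\kappa_1^2)$.

Let $g_+$ and $g_-$ be the maximum and minimum of $g$. As long as $g_+\le2$, we may apply Proposition 4.1 to (3.1) at the extremal sites. This gives
$$g_-+g_-^{-1}-W^{-300\delta}\le z\le g_++g_+^{-1}+W^{-300\delta}.$$
Thus $|g_+-1|\gtrsim\sqrt{\kappa_1}$. Since $g_+<1$ near $z=10$, this remains true along the grid. At $\kappa_1$ we obtain $1-g_x\asymp\sqrt{\kappa_1}$ for all $x$, and the three conditions follow.

*Step 2: a bound on $v$.* Let $\kappa$ be good, and let $\mathcal R$ be the error in (4.1). Then
$$\theta\Delta(v-Y)+v^2+mY=\kappa+\mathcal R.$$
At a minimum of $v-Y$, we have $v^2\lesssim\nu^2+\|\mathcal R\|$. This bounds $v$ from below everywhere, while $\bar v\le w$ bounds it from above. Therefore $\|v\|^2\lesssim\nu^2+\|\mathcal R\|$. Since $\|v\|\le2c_0$, we can absorb the terms of $\mathcal R$ that involve $v$, provided $c_0$ is small. We obtain
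$$\|v\|\lesssim\nu,\qquad\|\mathcal R\|\le W^{-9\delta}\nu^2,\qquad\|g-1\|=o(1).\tag{4.2}$$

*Step 3: separation from $w$.* Suppose also that $\tau=\kappa-\Lambda\ge W^{-\delta}\kappa_*$. Then $\nu^2\lesssim W^{3\delta}\tau$, so $\psi=w-v$ satisfies
$$(\theta\Delta+w+v)\psi\le-\tau/2.\tag{4.3}$$
Evaluating at a minimum of $\psi$ gives $|\min\psi|\gtrsim\tau/\nu\gtrsim W^{-3\delta}\nu$. On the other hand, $\bar v\le w$ implies $\psi\ge-W^{-500\delta}m$. Hence
$$W^{-3\delta}\nu\lesssim\psi\lesssim\nu.\tag{4.4}$$

*Step 4: improving the bound on $F_a$.* Fix $a$ and put $t=c_0/(4M\sqrt q)$. Let $G_t$ be the resolvent with potential $V-t\mathbf 1_a$. By (2.1), $\|tK\mathbf 1_a\|\le W^{-500\delta}m$.

Let $\gamma_i$ be the eigenvalues of the restriction of $G$ to the block $a$. They satisfy $\sum_i\gamma_i^2=M^2F_a$, so $t\gamma_i\le c_0/4$. It follows that
$$(1+c_0/4)^{-1}G\le G_t\le G.$$
The quantities $g_x$ and $F_b$ are increasing in the order of positive matrices. Thus Proposition 4.2 and the argument of Step 2 apply to $G_t$, and give functions $\bar v_t\le\bar v$ and $v_t$.

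The function $v'=v_t+tK\mathbf 1_a$ solves
$$\theta\Delta v'+v'^2+f=\kappa+O(W^{-9\delta}\nu^2),$$
and $v'\le w$ by (4.4). Using (4.3), we get
$$(\theta\Delta+v+v')(v-v')=O(W^{-9\delta}\nu^2),\qquad(\theta\Delta+v+v')\psi\le-\tau/2.$$
Evaluating at a maximum of $(v-v')/\psi$ gives
$$v-v'\le CW^{-9\delta}\nu^2\psi/\tau\le CW^{-6\delta}\nu.$$

The restriction of $G_t$ to $a$ has eigenvalues $\gamma_i/(1+t\gamma_i)$. Therefore
$$\bar v(a)-\bar v_t(a)=\frac1M\sum_i\frac{t\gamma_i^2}{1+t\gamma_i}\gtrsim\frac{F_a}{\sqrt q}.$$
We conclude that
$$F_a\lesssim W^{-6\delta}\nu\sqrt q=W^{-\delta}q.\tag{4.5}$$

*Step 5: the upper bound.* At a good point, $\|G\|\le\operatorname{Tr}G\le2N$. Lowering $z$ by $N^{-10}$ therefore preserves positivity, and changes $G$ by a factor $1+O(N^{-9})$ in matrix order. By (4.2), (4.4) and (4.5), the next grid point is good.

Set $\tau_0=W^{-\delta}\kappa_*$. By induction, all grid points in $[\Lambda+\tau_0,\kappa_1]$ are good. In particular, $\lambda_{\max}(H+V)\le E_*+\Lambda+2\tau_0$.

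*Step 6: the lower bound.* Suppose that $\lambda_{\max}(H+V)<E_*+\Lambda-2\tau_0$. For $j=-1,1,2$, let $G^{(j)}$ be the resolvent at the first grid point above $\Lambda+j\tau_0$. The spectral theorem gives
$$G^{(-1)}\le CG^{(1)},\qquad0\le G^{(-1)}-G^{(1)}\le C\big(G^{(1)}-G^{(2)}\big).$$
At these three points $\nu\asymp W^\delta m$, and (4.2) holds for $j=1,2$. Hence $G^{(-1)}$ satisfies $F_a\lesssim q$, $\|g-1\|=o(1)$ and $\|\bar v\|\lesssim\nu$.

Apply Proposition 4.2 with a constant multiple of $q$. It yields a function $v$ with
$$\theta\Delta v+v^2+f\le\Lambda-\tau_0/2.$$
This contradicts (1.2). ∎

We shall use the following consequence. For $V$ as in Theorem 4.3, the variational principle gives, with very high probability,
$$\langle u,Vu\rangle\le\Lambda(Z+V)-\Lambda(Z)+4W^{-\delta}\kappa_*.\tag{4.6}$$

## 5. Proof of Theorem 1.3

In both cases $\sigma\asymp\kappa_*$. We place $a\in\mathbb T$ at $a/n$ and interpolate functions multilinearly. For a continuous test function $\psi$, let $\psi_W(a)$ be its average over the cell of $a$. For small fixed $t$, the potential $V=t\sigma\psi_W$ satisfies $\|KV\|\le m$, and $\langle u,Vu\rangle=t\sigma\int\psi\,\mathrm d\mu$.

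**5.1. The critical case.** Here $n\to\infty$. The variable
$$\frac1{\sigma n^d}\sum_a\psi_W(a)Z(a)=\frac1{\sigma N}\sum_{\{x,y\}}\big(\psi_W([x])+\psi_W([y])\big)\big(H_{xy}^2-\mathbb EH_{xy}^2\big)$$
is a sum of independent, uniformly small terms. Its variance tends to $\int\psi^2$, so it converges in law to $\langle\xi,\psi\rangle$.

Let $Y_W=(1-\alpha_Wn^2\Delta)^{-1}Z/\sigma$. For every $p\ge2$, Rosenthal's inequality and Parseval's identity give $\|Y_W(x)\|_p\lesssim1$ and
$$\|Y_W(x)-Y_W(y)\|_p^2\lesssim\sum_{k\in\mathbb Z^d}\frac{\min\{1,|k|^2|x-y|^2\}}{(1+|k|^2)^2}\lesssim|x-y|^{1/2}.\tag{5.1}$$
By Kolmogorov's criterion, $Y_W$ converges in law, in the uniform norm, to $Y=(1-\alpha\Delta)^{-1}\xi$. By Skorokhod's theorem, it suffices to study the variational problem along a sequence with $Y_W\to Y$ uniformly. Along such a sequence, the resolvent identity gives $\|KZ\|\lesssim m$.

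Take the solution of (2.4) for $f=Z+t\sigma\psi_W$. Rescale it by setting $w_W=w/\sqrt\sigma$, $\rho_W=n^d\rho$ and $\mathcal L_W=\Lambda(f)/\sigma$. Then
$$\alpha_Wn^2\Delta(w_W-Y_W)+w_W^2+Y_W+t\psi_W=\mathcal L_W,\qquad\alpha_Wn^2\Delta\rho_W+2w_W\rho_W=0.$$
Lemma 2.2 bounds $\mathcal L_W$ and $w_W$. By Lemma 2.1, $w_W-Y_W$ and $\log\rho_W$ are then uniformly Lipschitz. So subsequential uniform limits exist, and they solve (1.3) with $\xi$ replaced by $\xi+t\psi$. This proves existence, since every $\alpha$ is the limit of $\alpha_W$ along some sequence satisfying (1.1) for small $\varepsilon$.

For uniqueness, let $(\mathcal L,w,\rho)$ be a solution. Let $w'$ be a continuous solution of the first equation with right side $\kappa$. Subtracting the equations and testing against $\rho$ gives
$$\kappa-\mathcal L=\int\rho\,(w'-w)^2.$$
The integration by parts is valid because $w'-w$ and $\rho$ have continuous Laplacians. Thus $\mathcal L$ is the solvability threshold, and $w$ is unique. The density $\rho$ is unique because it is the positive ground state of $\alpha\Delta+2w$.

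Hence the full sequence converges to a triple $(\mathcal L^t,w^t,\rho^t)$. The bounds above are uniform in small $t$, so the same compactness argument gives $\rho^t\to\rho^0$ as $t\to0$.

Finally, (2.5) and (4.6) imply
$$t\int\psi\,\mathrm d\mu\le t\,n^{-d}\sum_a\psi_W(a)\rho_W(a)+o(1),$$
where $\rho_W$ is the maximizer at parameter $t$. Use both signs of $t$, let $W\to\infty$, and then let $t\to0$. This shows that $\int\psi\,\mathrm d\mu$ differs by $o(1)$ in probability from the average of $\psi$ against the maximizer at $t=0$. Together with Theorem 1.2, this proves (ii).

**5.2. The Gaussian case.** Let $\bar f$ be the mean of $f=Z+t\sigma\psi_W$. Averaging over $a$ in (1.2), and testing with $v=(-\theta\Delta)^{-1}(f-\bar f)$, gives
$$0\le\frac{\Lambda(f)-\bar f}\sigma\le\alpha_W^{-2}\,\big\|(n^2\Delta)^{-1}(f-\bar f)/\sigma\big\|^2.$$
The last norm is tight, by the estimate used in (5.1). Therefore
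$$\Lambda(f)/\sigma=\bar Z/\sigma+t\int\psi+o(1)$$
in probability. The central limit theorem gives $\bar Z/\sigma\to\mathcal N(0,1)$. Applying (4.6) with both signs of $t$ gives $\int\psi\,\mathrm d\mu\to\int\psi$. This proves (i). ∎

## 6. Proof of Theorem 1.4

For (ii), take $V=c\kappa_*(\ell_*^d/|I|)^{1/2}\mathbf 1_I$. By Cauchy–Schwarz and (2.1), $\|KV\|\le m$ for small $c$. By Lemma 2.2, the right side of (4.6) is $O_\prec(\kappa_*)$, which is the claim.

For (i), it suffices to take $\gamma\le\delta/2$ and find a cube of side at most $W^{2\gamma}\ell$. Put $r_1=W^\gamma r$ and $r_2=r_1(\log W)^2$. We may assume that $n\ge100r_2$, so that $r=m^{-1/2}$.

Call two cubes in $\mathbb T$ *adjacent* if their distance is at most one. Choose a family of cubes $Q$, with sides between $3r_2$ and $10r_2$, such that every ball of radius $r_2$ lies in one of them and each is adjacent to $O(1)$ others. Define
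$$\Lambda_Q=\Lambda(Z\mathbf 1_Q-\mathbf 1_{Q^c}).$$
Since $Z\ge-1$, we have $\Lambda_Q\le\Lambda(Z)$. Moreover, $\Lambda_Q$ is independent of the collection of all $\Lambda_{Q'}$ with $Q'$ not adjacent to $Q$.

Let $\chi_b$ be the periodization of $a\mapsto\exp\big(-(1+|a-b|_2^2/r_1^2)^{1/2}\big)$. It satisfies $|\nabla\chi_b|\lesssim\chi_b/r_1$ and $|\Delta\chi_b|\lesssim\chi_b/r_1^2$.

*Step 1: localizing the functional.* We claim that, for $0\le V\le\kappa_*$,
$$\Lambda(Z+V)\le\max_Q\big(\Lambda_Q+\max_{a\in Q}V(a)\big)+O_\prec(W^{-2\gamma}\kappa_*).\tag{6.1}$$
The argument is an analogue of IMS localization for Schrödinger operators.

Take $(w,\rho)$ from (2.4) for $Z+V$. Lemmas 2.1 and 2.2 give $|\nabla\rho|\prec\rho/r$. Let $b$ maximize $\rho$, and let $\rho'$ be the probability vector proportional to $\rho\chi_b$. By (2.4),
$$\Big(w+\frac{\theta\Delta\rho'}{2\rho'}\Big)(a)=\frac\theta2\sum_{a'\sim a}\frac{\rho(a')}{\rho(a)}\,\frac{\chi_b(a')-\chi_b(a)}{\chi_b(a)}\prec\frac1{rr_1}=W^{-\gamma}m.$$
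By (2.5), $\rho'$ is a maximizer up to an error $O_\prec(W^{-2\gamma}\kappa_*)$. Its mass beyond distance $r_2$ from $b$ is smaller than any power of $W$. Using $\rho'$ as a trial vector for a cube that contains this ball proves (6.1).

*Step 2: anticoncentration.* Put $t=W^{-7\gamma/4}\kappa_*$. We claim that, uniformly in $y\in\mathbb R$ and $Q$, and for every $C$,
$$\mathbb P(|\Lambda_Q-y|\le t)\le o(1)\,\mathbb P(\Lambda_Q>y)+O(W^{-C}).\tag{6.2}$$

Let $\tau=8^jt$ with $1\le j\le\log\log W$. Add independent edges so that $p_{xy}$ becomes $(1+\tau)p_{xy}$ for every pair touching $Q$. Denote the resulting quantities by $Z^\tau$ and $\Lambda_Q^\tau$, keeping the original centring constant in $Z^\tau$.

Under the new law, the log-likelihood ratio is a sum of independent terms of size $O(\tau)$. Its mean and variance are
$$O(\tau^2DMr_2^d)\prec W^{(d-7/2)\gamma}\le W^{-\gamma/2}.$$
By Bernstein's inequality, the ratio is at most $2$ with very high probability. Hence, for every interval $J$,
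$$\mathbb P(\Lambda_Q^\tau\in J)\le2\,\mathbb P(\Lambda_Q\in J)+O(W^{-C}).\tag{6.3}$$

We next estimate $\Lambda_Q^\tau-\Lambda_Q$. For any $f$ and any positive probability vector $\rho$, Cauchy–Schwarz gives
$$|\langle f,\rho\rangle|=|\langle Kf,(m-\theta\Delta)\rho\rangle|\le\|Kf\|\big(m+2\sqrt{\mathcal I(\rho)}\big).\tag{6.4}$$
By Lemma 2.3, $\|K(Z\mathbf 1_Q)\|\prec m$. Using the normalized $\chi_b$, centred in $Q$, as a trial vector shows that $\Lambda_Q\ge-O_\prec(\kappa_*)$. By (6.4), the maximizer for $\Lambda_Q$ then satisfies
$$\mathcal I(\rho)+\rho(Q^c)\prec\kappa_*.\tag{6.5}$$

On $Q$ we have $Z^\tau-Z=\tau(1+o(1))+Z'$, where $Z'$ is centred. Bernstein's inequality and (2.1) give
$$\|K(Z'\mathbf 1_Q)\|\prec m\sqrt\tau+K_{aa}/(DM)\lesssim m^2.$$
So (6.5) also holds for the maximizer for $\Lambda_Q^\tau$. The difference $\Lambda_Q^\tau-\Lambda_Q$ lies between the averages of $(Z^\tau-Z)\mathbf 1_Q$ against the two maximizers. By (6.4) and (6.5), both averages equal $\tau(1+o(1))+O_\prec(m^3)$. Thus, with very high probability,
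$$\tau/2\le\Lambda_Q^\tau-\Lambda_Q\le2\tau.$$

On this event, $|\Lambda_Q-y|\le t$ implies $\Lambda_Q^\tau\in y+[3\tau/8,17\tau/8]$. These intervals lie above $y$ and are disjoint for different $j$. Summing (6.3) over $j$ proves (6.2).

*Step 3: conclusion.* Let $\Lambda_Q'$ be the maximum of $\Lambda_{Q'}$ over the cubes $Q'$ not adjacent to $Q$. Cubes with $\Lambda_Q>\Lambda_Q'$ are pairwise adjacent, so there are only $O(1)$ of them. Independence and (6.2) therefore give
$$\sum_Q\mathbb P(|\Lambda_Q-\Lambda_Q'|\le t)\le o(1)\sum_Q\mathbb P(\Lambda_Q>\Lambda_Q')+o(1)=o(1).$$
With probability $1-o(1)$, a cube $Q$ that maximizes $\Lambda_Q$ thus satisfies $\Lambda_Q\ge\Lambda_Q'+t$.

Let $Q^+$ be the union of the cubes adjacent to $Q$, and let $V=t\mathbf 1_{(Q^+)^c}$. There are only polynomially many possible $V$. By (6.1),
$$\Lambda(Z+V)\le\Lambda(Z)+O_\prec(W^{-2\gamma}\kappa_*).$$
Now (4.6) shows that the mass of $u$ outside $Q^+$ is $O_\prec(W^{-\gamma/4})$. Since $Q^+$ has diameter $O(Wr_2)$ in the original lattice, (i) follows. ∎

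## 7. The reference solution and the proof of Proposition 4.2

**7.1. The linearized equation.** Let $S_{xy}=s_{[x][y]}/M$ and $B_{xy}=H_{xy}^2-S_{xy}$. Define
$$\Omega=\Big\{\|B\|\le\eta,\ \ \Big|\sum_{y\in b}B_{xy}\Big|\le\eta\text{ for all }x,b\Big\}.$$
By the scalar and matrix Bernstein inequalities, $\Omega$ has very high probability. We work on $\Omega$, and set the random objects constructed below to zero off $\Omega$.

In this section, estimates for $N\times N$ matrices refer to the following norm: the largest row or column sum of $e^{|[x]-[y]|}|T_{xy}|$. It is submultiplicative. It controls the action of $T$ in the supremum norm and, by the Schur test, in the norm
$$\|f\|_{(2)}=\max_a\Big(\frac1M\sum_{x\in a}f_x^2\Big)^{1/2}.$$
In this matrix norm, $B=O(1)$, while $BP$ and $PB$ are $O(\eta)$.

The matrix $(P^\perp BP^\perp)^j$ has range $j$ blocks and operator norm at most $\eta^j$. It is therefore $O_j(\sqrt M\eta^j)$, which tends to zero for some fixed $j$. A Neumann series gives
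$$(I-P^\perp BP^\perp)^{-1}=O(1).\tag{7.1}$$

For $\|g-1\|\le1/2$, expanding $\omega$ gives
$$\Psi_x(g)=g_x^{-1}+\sum_yH_{xy}^2g_y+\sum_yH_{xy}^4\,\varpi(H_{xy}^2,g_x,g_y),\tag{7.2}$$
where $\varpi$ has bounded derivatives. Hence $\Psi'(g)=-g^{-2}+S+B+O(1/D)$.

Let $T$ be an average of such Jacobians at points with $\|g-1\|\le c_0$. If $c_0$ is small, then (7.1) and $S=PSP$ show that $P^\perp TP^\perp$ has an inverse $\mathcal N=O(1)$ on the range of $P^\perp$. Extend $\mathcal N$ by zero on the range of $P$, and set
$$\Theta=P-PT\mathcal N,\qquad\widetilde\Theta=P-\mathcal NTP,\qquad\mathcal A=PTP-PT\mathcal NTP.$$
Then
$$\Theta T=T\widetilde\Theta=\mathcal A,\qquad\Theta P=P\widetilde\Theta=P.\tag{7.3}$$

If the points $g$ used to define $T$ satisfy $\|P^\perp g\|\le\eta'$, then
$$PTP^\perp,\ P^\perp TP=O(\eta+\eta').\tag{7.4}$$
When $\eta'\lesssim\eta$, the factor $P$ on the left of $\Theta$ gives the entrywise bound
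$$|(\Theta-P)_{xy}|\lesssim\eta M^{-1}e^{-|[x]-[y]|}.\tag{7.5}$$

**7.2. Construction of $E_*$.** For a constant $\varphi$ with $|\varphi-1|\le c_0/2$, we have $P^\perp\Psi(\varphi)=O(\eta)$. Take $\mathcal N$ for $T=\Psi'(\varphi)$. The map $f\mapsto f-\mathcal N\Psi(\varphi+f)$ is a contraction on a small ball in the range of $P^\perp$. Its fixed point gives a vector $g^*$, continuous in $\varphi$, such that
$$Pg^*=\varphi,\qquad g^*=\varphi+O(\eta),\qquad\zeta:=\Psi(g^*)\text{ is block-constant}.$$
This vector depends only on the squared entries of $H$.

From now on, $T,\Theta,\widetilde\Theta$ and $\mathcal A$ refer to $\Psi'(g^*)$. As a matrix on $\mathbb T$,
$$\mathcal A_{ab}=s_{ab}-\varphi^{-2}\delta_{ab}+O(\eta e^{-|a-b|}).$$
By translation and reflection symmetry, $\bar{\mathcal A}=\mathbb E[\mathcal A\mid\Omega]$ is an even convolution. Its row sum is $1-\varphi^{-2}+O(\eta)$. By the intermediate value theorem, we can choose $\varphi=1+O(\eta)$ so that this sum vanishes. Define
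$$E_*=\mathbb E[\zeta(a)\mid\Omega]=2+O(\eta).$$

We have $\bar{\mathcal A}=\theta\Delta+\mathcal E$, where the kernel of $\mathcal E$ is even, has sum zero, and is $O(\eta e^{-|b|})$. By (2.2),
$$\|\mathcal EK\|_{\ell^\infty\to\ell^\infty}\lesssim\eta\log W.\tag{7.6}$$

**Lemma 7.1.** *We have $\|K(\zeta-E_*-Z)\|\prec\eta m$ and $\|\mathcal A-\bar{\mathcal A}\|_{\ell^\infty\to\ell^\infty}\prec(DM)^{-1/2}$.*

*Proof.* Resample $H_{xy}$, and mark the new objects with hats. Both configurations lie in $\Omega$ with very high probability. Put $j=\widehat\Psi(g^*)-\Psi(g^*)$. This vector is supported on $\{x,y\}$, where it equals $(\widehat H_{xy}^2-H_{xy}^2)(1+O(\eta))$.

Let $T_1$ be the average of $\widehat\Psi'$ along the segment from $g^*$ to $\widehat g^*$, with associated operators $\mathcal N_1,\Theta_1$. Then
$$T_1(\widehat g^*-g^*)+j=\widehat\zeta-\zeta.$$
Since $P(\widehat g^*-g^*)=0$, this implies
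$$\widehat g^*-g^*=-\mathcal N_1j,\qquad\widehat\zeta-\zeta=\Theta_1j.$$
By (7.5), resampling changes $\zeta(a)-Z(a)$ by $O(\eta e^{-|a-[x]|}/(DM))$. Lemma 2.3 and (2.1) prove the first bound.

The formula for $\widehat g^*-g^*$ and (7.2) also give
$$\sum_{x',y'}e^{|[x']-[x]|}\,|(\widehat T-T)_{x'y'}|\lesssim1/D.$$
By (7.3), $\widehat{\mathcal A}-\mathcal A=\widehat\Theta(\widehat T-T)\widetilde\Theta$. Thus $\mathcal A_{ab}$ changes by $O(e^{-|a-[x]|}/(DM))$. Apply Lemma 2.3 for $|a-b|\le(\log W)^2$, and use exponential decay for the other entries. ∎

**7.3. Proof of Proposition 4.2.** Write $g-g^*=\bar v+v^\perp$, where $Pv^\perp=0$. Equation (3.1) becomes
$$\Psi(g)-\Psi(g^*)=\kappa-(\zeta-E_*)-V-R/g.\tag{7.7}$$

*The component $v^\perp$.* Let $T_2$ be the average of $\Psi'$ along the segment from $g^*$ to $g$. Applying $P^\perp$ to (7.7) gives
$$v^\perp=-\mathcal N_2(T_2\bar v+R/g).$$
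By (7.4), $\|v^\perp\|\lesssim(\eta+\|v^\perp\|)\|\bar v\|+\|R\|$. Put $\eta_1=\eta+q^{1/4}$. For small $c_0$, Proposition 4.1 gives the first of the following bounds, and the same identity in the norm $\|\cdot\|_{(2)}$ gives the second:
$$\|v^\perp\|\prec\eta_1,\qquad\|v^\perp\|_{(2)}\prec\eta_1\|\bar v\|+\sqrt q.\tag{7.8}$$
This proves the assertion about $P^\perp g$.

*The component $\bar v$.* We apply $\Theta$ to (7.7) and expand at $g^*$. By (7.3), the linear term is $\mathcal A\bar v$.

The Taylor remainder of $1/g$ is $(g-g^*)^2/(g^{*2}g)$. The absolute value of the remainder of the last sum in (7.2) has block averages $O(D^{-1}\|g-g^*\|_{(2)}^2)$. Moreover, $P((g-g^*)^2)=\bar v^2+P((v^\perp)^2)$. By (7.5) and (7.8),
$$\Theta\big(\Psi(g)-\Psi(g^*)\big)=\mathcal A\bar v+\bar v^2+O(\|\bar v\|^3)+O_\prec(\eta_1\|\bar v\|^2+q).$$

For the term $R/g$, use
$$\frac1g=\frac1{g^*}-\frac{\bar v}{g^{*2}}+O(|v^\perp|+\bar v^2).$$
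The entries of $\Theta$ are $O(M^{-1}e^{-|[x]-[y]|})$. Both $\Theta$ and $g^*$ depend only on the squared entries of $H$, and $\bar v$ is constant on blocks. Proposition 4.1 therefore bounds the contribution of the first two terms to $\Theta(R/g)$ by $O_\prec(q)$. By Cauchy–Schwarz, the rest contributes
$$O\big(\|R\|_{(2)}(\|v^\perp\|_{(2)}+\|\bar v\|^2)\big)\prec q+\eta_1\|\bar v\|^2.$$

By Lemma 7.1 we may replace $\mathcal A$ with $\bar{\mathcal A}$, because $(DM)^{-1/2}\|\bar v\|\le\eta\|\bar v\|^2+q$. We arrive at
$$(m-\bar{\mathcal A})\bar v=\zeta-E_*+V+\Phi,$$
where
$$\Phi=m\bar v+\bar v^2-\kappa+O(\|\bar v\|^3)+O_\prec(\eta_1\|\bar v\|^2+q).$$

*Removing the corrections.* We have $m-\bar{\mathcal A}=(I-\mathcal EK)(m-\theta\Delta)$. By (7.6), the convolution $U=(I-\mathcal EK)^{-1}$ equals $I+O(\eta\log W)$ on $\ell^\infty$. Define
$$v_0=UK(\zeta-E_*-Z)+(U-I)K(Z+V),\qquad v=\bar v-v_0.$$
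Lemma 7.1 and (2.6) give $\|v_0\|\prec\eta m$. Since convolutions commute,
$$(m-\theta\Delta)v=Z+V+U\Phi.$$
Replacing $U$ by $I$, and $\bar v$ by $v$ in $\Phi$, costs $O_\prec(\eta(\kappa_*+|\kappa|+\|v\|^2)+q)$. This is (4.1). ∎

## 8. Proof of Proposition 4.1

**8.1. Averages over multigraphs.**

**Lemma 8.1.** *Suppose that $G>0$, $\max_xg_x\le5$ and $\max_aF_a\le5q$. Consider a fixed loopless multigraph in which each edge carries its own symmetric matrix $Y$ with $0\le Y\le CG$. Suppose that $j$ vertices are free and have degree at least two, and that the others are assigned fixed sites. Average each free vertex independently over a block. Then the average of $\prod_{\text{edges }xy}|Y_{xy}|$ is $O(q^{j/2})$.*

*Proof.* Write $Y^{ab}$ for the blocks of $Y$. Positivity gives
$$\|Y^{ab}\|_{\rm HS}^2\le\|Y^{aa}\|_{\rm HS}\|Y^{bb}\|_{\rm HS},\qquad Y\mathbf 1_aY\le\|Y^{aa}\|\,Y.$$
Hence
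$$|Y_{xy}|\lesssim1,\qquad\frac1{M^2}\sum_{x\in a,\,y\in b}Y_{xy}^2\lesssim q,\qquad\frac1M\sum_{y\in a}Y_{xy}^2\lesssim\sqrt q.\tag{8.1}$$

Split each fixed vertex into copies of degree one, and treat each connected component separately. For an odd cycle, bound the sum by the product of the Hilbert–Schmidt norms.

Any other component has a two-colouring of its edges in which each vertex of degree at least two meets both colours [4, Lemma 6.1.1]. By Cauchy–Schwarz, it suffices to bound the average of $\prod Y_{xy}^2$ over an edge set that covers all free vertices. Since the entries are bounded, we may take this cover to be minimal.

The components of a minimal cover are of two kinds. An edge joining a free vertex to a fixed one contributes $O(\sqrt q)$. A star of free vertices with $i\ge1$ edges contributes $O(q\cdot q^{(i-1)/2})$. In both cases we gain $\sqrt q$ per free vertex. ∎

**8.2. The cutoff.** Put $h=D^{-1/2}$ and $k=\lceil(\log W)^2\rceil$, and define
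$$\mathcal Y=\sum_x(g_x/4)^k+\sum_a(F_a/(4q))^k.$$
Let $\chi_0:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set $\chi=\chi_0(\mathcal Y)$ if $z-V-H>0$, and $\chi=0$ otherwise. Then $\chi=1$ on $\Xi(q)$.

Write
$$\mathcal X_1=\sum_{x\in a}\beta_xR_x,\qquad\mathcal X_2=\sum_{x\in a}R_x^2,\qquad\mathcal X_3=R_x.$$
By Markov's inequality, it suffices to prove that, for each fixed even $p$,
$$\mathbb E\chi\mathcal X_1^p+\mathbb E\chi\mathcal X_2^p\prec(Mq)^p,\qquad\mathbb E\chi\mathcal X_3^p\prec(q^{1/4}+h)^p.\tag{8.2}$$

Expand these powers. Apart from the weights $\beta_x$, each term has the form
$$\chi\prod_{e\in\Gamma}R_e^{k_e},\tag{8.3}$$
where $\Gamma$ is a graph with at most $2p$ edges and $k_e\ge1$. The term vanishes unless $A_e=1$ for all $e\in\Gamma$.

Fix the entries outside $\Gamma$, and regard (8.3) as a function of $(H_e)_{e\in\Gamma}\in[-Ch,Ch]^\Gamma$. Suppose that $\chi\ne0$ at some point of this cube. At that point the diagonal of $G$ is bounded, so every displacement $H'$ within the cube satisfies $\|G^{1/2}H'G^{1/2}\|=O(h)$. Thus $G$ stays positive on the whole cube, and varies by a factor $1+O(h)$ in matrix order.

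Since $kh\to0$, we have $\mathcal Y\le3$ on the cube, and (8.3) is smooth there. In particular, the resolvent $G^0$ at the centre of the cube satisfies the hypotheses of Lemma 8.1.

**8.3. The expansion.** We Taylor expand (8.3) at the centre. By the resolvent rule, its derivatives are linear combinations of products of entries, indexed by vertices of $\Gamma$, of the matrices
$$G,\qquad G\mathbf 1_{\{x\}}G,\qquad\frac{G\mathbf 1_bG}{M\sqrt q},\qquad\frac{G\mathbf 1_bG\mathbf 1_bG}{M^2q}.\tag{8.4}$$
Each of these lies between $0$ and $CG$, because $g_x\le5$ and $\|G^{1/2}\mathbf 1_bG^{1/2}\|\le M\sqrt{F_b}$.

The labels $x,b$ in (8.4) come from differentiating $\mathcal Y$. For fixed $i$, Hölder's inequality gives
$$\sum_x(g_x/4)^{k-i}+\sum_b(F_b/(4q))^{k-i}\lesssim1.$$
So the coefficients in a derivative of order $j$ have total absolute sum $O(k^j)$. They depend on the vertices of $\Gamma$ only through $G^0$. The Taylor remainder of order $j$ is $O((kh)^j)$. For large fixed $j$, it is negligible even after summation over $\Gamma$.

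Now average over the signs of $(H_e)_{e\in\Gamma}$. This does not affect the weights $\beta_x$. We claim that every surviving monomial has two properties:

(a) its degree in $H_e$ is even and at least $\max\{2,k_e\}$;

(b) every leaf of $\Gamma$ occurs in at least two off-diagonal matrix entries.

Property (a) holds because $R_e$ vanishes at $H_e=0$.

For (b), let $x$ be a leaf, with edge $e=xy$. The Taylor coefficients of $R_e$ are universal polynomials in the restriction of $G^0$ to the vertices of $\Gamma$. Suppose that the off-diagonal entries in row $x$ of this restriction vanish. They still vanish after all edges of $\Gamma$ other than $e$ are inserted. After $e$ is inserted, the restriction of $G$ to $\{x,y\}$ therefore has the form
$$\begin{pmatrix}c&-H_e\\-H_e&c'\end{pmatrix}^{-1}.$$
For such a matrix, $H_eG_{xy}\ge0$ and
$$H_eG_{xy}+(H_eG_{xy})^2=H_e^2g_xg_y.$$
This says precisely that $R_e=0$. Hence every monomial in the expansion of $R_e$ contains an off-diagonal entry with index $x$.

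Moreover, the number of occurrences of the index $x$ in a monomial of (8.3) has the same parity as its degree in $H_e$. This holds for the expression defining $R_e$, and each differentiation in $H_e$ adds one index $x$. By (a), the number of occurrences is even. Diagonal entries contribute two each, so (b) follows.

**8.4. Summation.** The matrix $G^0$ is independent of the entries in $\Gamma$, and those edges are all present with probability $\prod_ep_e$. The law of $G^0$ is that of $G$ conditioned on their absence, an event of probability $1-o(1)$. After taking absolute values, we may therefore replace $G^0$ by $G$ in the expectation, at the cost of a factor $2$. We keep the indicator of the hypotheses of Lemma 8.1.

We can now sum over the vertices of $\Gamma$ with $G$ fixed. There are $O(1)$ possible shapes of $\Gamma$ and choices of the multiplicities $k_e$. By (a), each edge contributes
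$$p_eh^{\max\{2,k_e\}}\le M^{-1}h^{(k_e-2)_+}.$$
By (b) and Lemma 8.1, each summed leaf gains a factor $\sqrt q$.

For $\mathcal X_1$ and $\mathcal X_2$, the graph $\Gamma$ has at most $p$ components. Each meets the block $a$, so every vertex ranges over $O(1)$ blocks. A component containing a cycle has no more vertices than edges, and contributes $O(1)$. A tree has one more vertex than edges and at least two leaves, and contributes $O(Mq)$. Since $Mq\ge1$, the first bound in (8.2) follows.

For $\mathcal X_3$, the graph $\Gamma$ is a star with fixed centre $x$. Its total contribution is
$$O_\prec\Big(\prod_{e\in\Gamma}\sqrt q\,h^{(k_e-2)_+}\Big)\prec(q^{1/4}+h)^p,$$
because $\sum_ek_e=p$. This proves (8.2). ∎

## Appendix A. Proof of Lemma 2.2

The function minimized in (1.2) is convex. It is coercive, since it is at least the average of $v^2+f$. Let $w$ be a minimizer.

The subgradient condition gives a probability vector $\rho$, supported where the maximum in (1.2) is attained, with $\theta\Delta\rho+2w\rho=0$. If $\rho$ vanished at a site, this equation would force it to vanish at all neighbouring sites. Hence $\rho>0$, and (2.4) follows. Substituting $f=\Lambda(f)-\theta\Delta w-w^2$ and completing the square gives (2.5).

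Now let $Y=Kf$ satisfy $\|Y\|\le\beta m$. Testing (1.2) with $v=Y$ gives $\Lambda(f)\le\max(Y^2+mY)\le2\beta^2m^2$. Averaging (2.4) gives $\Lambda(f)\ge-\beta m^2$.

The function $y=w-Y$ satisfies
$$\theta\Delta y+w^2+mY=\Lambda(f).\tag{A.1}$$
Lift all functions periodically to $\mathbb Z^d$. Let $|y|$ attain its maximum $y_*$ at $a$, and set $\chi(b)=(1+m|b-a|_2^2)^{-2}$. Then $|\Delta\chi|\lesssim m\chi$ and $\sum\chi\lesssim m^{-d/2}$. Testing (A.1) against $\chi$ gives
$$\sum\chi y^2\lesssim\beta^2m^2\sum\chi+m\sum\chi|y|,$$
and hence
$$\sum\chi y^2\lesssim\beta^2m^{2-d/2}.\tag{A.2}$$

We may assume that $y_*\ge\beta m$, so that $\|\Delta y\|\lesssim y_*^2$. If $y_*\le1$, then (2.3) with $k=y_*^{-1/2}$ gives $\|\nabla y\|\lesssim y_*^{3/2}$. Thus $|y|\ge y_*/2$ and $\chi\gtrsim1$ on at least $cy_*^{-d/2}$ sites. If $y_*>1$, the site $a$ alone gives the same conclusion. By (A.2),
$$y_*^{2-d/2}\lesssim\beta^2m^{2-d/2}.$$
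Since $d\le3$, we obtain $y_*\lesssim\beta^4m$, and therefore $\|w\|\lesssim\beta^4m$. ∎
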